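\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{keylem}[thm]{Key Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{mthm}{Theorem}[section]
\newtheorem{mcor}[mthm]{Corollary}
\newtheorem{mfact}[mthm]{Fact}
\def\CH{{\mathrm{CH}}}
\def\Sel{{\mathrm{Sel}}}
\def\Gal{{\mathrm{Gal}}}
\def\Sp{{\mathrm{Sp}}}
\def\Spec{{\mathrm{Spec}}}
\def\Pic{{\mathrm{Pic}}}
\def\ur{{\mathrm{ur}}}
\def\dv{{\mathrm{div}}}
\def\rk{\operatorname{rank}}
\def\Sha{{\mathrm{I\!I\!I}}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\O{{\mathscr O}}
\def\oo{{\mathfrak o}}
\def\fA{{\mathfrak A}}
\def\fB{{\mathfrak B}}
\def\fC{{\mathfrak C}}
\def\fl{{\mathfrak l}}
\def\fp{{\mathfrak p}}
\def\cC{{\mathscr C}}
\def\cH{{\mathscr H}}
\def\cJ{{\mathscr J}}
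\def\cP{{\mathscr P}}
\def\cU{{\mathscr U}}
\def\cX{{\mathscr X}}
\def\cY{{\mathscr Y}}
\def\cZ{{\mathscr Z}}
\def\lra{\longrightarrow}
\def\ol#1{\overline{#1}}
\def\wt#1{\widetilde{#1}}

\begin{document}
\title[Weak Mordell--Weil theorem for zero-cycles]{A weak Mordell--Weil theorem for zero-cycles on products of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ and $C'$ be pointed curves of arbitrary positive genera over a number field. Suppose that the Galois action on the $2$-torsion of their Jacobians is as large as possible, and that their reductions at finitely many places satisfy certain open conditions. Assuming the finiteness of Tate--Shafarevich groups, we prove that the Chow group of zero-cycles on $C\times C'$ is finite modulo every power of $2$. The surfaces concerned include surfaces of general type with arbitrarily large geometric genus. We prove the same finiteness for the Chow group in codimension $2$ of a smooth model over a ring of $S$-integers, and deduce that the third unramified cohomology of the model with $\Z/2^r$-coefficients is finite.
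\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth projective surface over a number field $k$, and let $n$ be a positive integer. The weak Mordell--Weil theorem says that the Chow group of zero-cycles on a curve over $k$ is finite modulo $n$. The subject of this paper is its analogue in dimension two:
\begin{quote}
{\bf WMW}$(n)$: {\it The group $\CH_0(X)/n$ is finite.}
\end{quote}
This is expected for all $X$ and $n$, because the conjecture of Bass \cite{Ba} implies that $\CH_0(X)$ is finitely generated (see \cite{CT1} for a survey). The proof for curves uses the injectivity of the cycle class map modulo $n$. For a surface the image of that map is still finite, but its kernel is a quotient of an unramified cohomology group in degree $3$, about which little is known.

\begin{mfact}\label{fact}
Suppose that $H^2(X,\O_X)=0$ and that Bloch's conjecture holds for $X_{\mathbb C}$. Then $\CH_0(X)$ is finitely generated $($\cite{CTR}, \cite{Sa2}$)$.
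\end{mfact}

\noindent
Bloch's conjecture was proved in \cite{BKL} for surfaces not of general type, and a proof in general is announced in \cite{OA}. When $H^2(X,\O_X)\ne 0$, the available results concern special subgroups of $\CH_0(X)$. Langer and Saito \cite{LS} proved the finiteness of the $p$-primary torsion for certain self-products of elliptic curves. Saito and Sato \cite{SS1} derived it in general, for $p\ge5$, from a conjecture of Bloch and Kato. Gazaki and Love \cite{GL} showed, for many products of two curves, that the subgroup of the Albanese kernel coming from the rational points of the two Jacobians is finite. None of these results controls, modulo torsion, the closed points of large degree. We have found no case of {\bf WMW}$(n)$ with $n>1$ and $H^2(X,\O_X)\neq0$ in the literature.

\bigskip

Let $C$ and $C'$ be smooth projective geometrically connected curves over $k$ of genera $g,g'\ge1$, with rational points $o$ and $o'$. Let $J$ and $J'$ be their Jacobians. We say that a curve has {\it simple nodal reduction} at a finite place if it has a regular proper model there whose geometric closed fiber is integral and has exactly one singular point, an ordinary double point. We impose three conditions on the pair $(C,C')$:
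\begin{quote}
{\bf C1:} {\it $\Gal(k(J[2],J'[2])/k)=\Sp_{2g}(\F_2)\times\Sp_{2g'}(\F_2)$.}
\smallskip

\noindent
{\bf C2:} {\it There is a place prime to $2$ at which $C$ has simple nodal reduction and $C'$ has good reduction, and another one with the roles of $C$ and $C'$ exchanged.}
\smallskip

\noindent
{\bf C3:} {\it $C$ and $C'$ have good ordinary reduction at the places above $2$.}
\end{quote}
We also assume a case of the Tate--Shafarevich conjecture:
\begin{quote}
{\bf TS:} {\it For every finite extension $L/k$, the $2$-primary parts of $\Sha(J/L)$ and $\Sha(J'/L)$ are finite.}
\end{quote}
The preprint \cite{PC} quotes the finiteness of Tate--Shafarevich groups as recently established. We have not examined a proof, and we keep {\bf TS} as a hypothesis.

\begin{mthm}\label{main1}
Assume {\bf C1}, {\bf C2}, {\bf C3} and {\bf TS}. Then $\CH_0(C\times C')/2^r$ is finite for every $r\geq1$.
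\end{mthm}

\noindent
For any $g$ and $g'$ there are pairs satisfying {\bf C1}--{\bf C3} over a suitable number field. Indeed, {\bf C2} and {\bf C3} are open conditions at finitely many places. The universal curve has full symplectic monodromy, so {\bf C1} can be forced by prescribing Frobenius classes at finitely many further places. It remains to apply Moret-Bailly's theorem \cite{MB} to a parameter space of pairs of pointed curves. The surface $C\times C'$ has geometric genus $gg'$, and it is of general type if $g,g'\ge2$. Our method uses quadratic twists, and it says nothing about odd $n$ or about finite generation.

We actually prove a stronger statement. Let $S$ be a finite set of places of $k$ containing the infinite places, the places above $2$ and the places of bad reduction. Let $\oo$ be the ring of $S$-integers, let $\cC$ and $\cC'$ be the smooth proper models of the curves over $\oo$, and put $\cX:=\cC\times_\oo\cC'$.

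\begin{mthm}[{\bf \S\ref{sect4}}]\label{main2}
Under the assumptions of Theorem $\ref{main1}$, the group $\CH^2(\cX)/2^r$ is finite for every $r\geq 1$.
\end{mthm}

\noindent
Theorem \ref{main1} follows because $\CH_0(C\times C')$ is a quotient of $\CH^2(\cX)$. Now let $H^3_\ur(\cX,\mu_{2^r}^{\otimes2})$ be the group of classes in $H^3(k(C\times C'),\mu_{2^r}^{\otimes2})$ which are unramified along every divisor of $\cX$. The localization spectral sequence gives an exact sequence (see \cite{SS1}, \S4)
\[ H^3_{\text{\'et}}(\cX,\mu_{2^r}^{\otimes2})\lra H^3_\ur(\cX,\mu_{2^r}^{\otimes2})\lra \CH^2(\cX)/2^r, \]
whose first term is finite. Moreover the Somekawa group $K(k;J,J')$ of \cite{So} is a direct summand of $\CH_0(C\times C')$ by \cite{RS}, Corollary 2.4.1. Hence we have:

\begin{mcor}
Under the assumptions of Theorem $\ref{main1}$, the groups $H^3_\ur(\cX,\mu_{2^r}^{\otimes2})$ and $K(k;J,J')/2^r$ are finite for every $r\ge1$.
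\end{mcor}

\bigskip

Here is an outline of the proof. Up to torsion and a finitely generated group, $\CH^2(\cX)$ is generated by symbols $[P,Q]_L$ with $P\in J(L)$ and $Q\in J'(L)$. Such a symbol is divisible by $2$ if $Q$ is a norm from a field over which $P$ is divisible by $2$. This is the argument familiar from Tate's work on $K_2$ \cite{Ta}. It cannot be applied directly, because there is no way to make a given point a norm from a given field.

We therefore also allow symbols on simultaneous quadratic twists of $J$ and $J'$. Two symbols on different twists are congruent modulo $2$ when their points have the same Kummer classes. So we may pass to a twist whose Selmer groups are as small as possible, and there {\bf TS} supplies the points we need. This way of producing points is due to Swinnerton-Dyer (see \cite{SSD}). We use it in the form developed by Mazur--Rubin \cite{MR} and Harpaz--Skorobogatov \cite{HS}, and the role of the nodal places is taken from \cite{HS}. See \cite{CSS} for other recent work on zero-cycles and products of curves.

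The argument works only for symbols which are trivial at the places in $S$ and unramified elsewhere. The second half of the proof is a moving lemma which brings every element of a subgroup of finite index into that form.

\bigskip

The sections are arranged as follows. In \S\ref{sect2} we enlarge the base field and define the symbols. In \S\ref{sect3} we prove the divisibility of locally trivial symbols; this is the only place where {\bf TS} is used. In \S\ref{sect4} we reduce Theorem \ref{main2} to Key Lemma \ref{key}, which is proved in \S\ref{sect5}.

\section*{Notation}

\noindent
1.5. Number fields are taken inside a fixed algebraic closure $\ol k$, and $G_L$ is the absolute Galois group of a field $L$. For $L/k$ finite, $S_L$ is the set of places above $S$, and $\oo_L$ is the ring of $S_L$-integers. A quadratic character may be trivial, and $\chi_d$ is the character attached to $d\in L^\times$. We write $\mathfrak S_n$ for the symmetric group.

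\medskip
\noindent
1.6. For an abelian variety $A$ over $L$ and a quadratic character $\chi$ of $G_L$, we identify the points of the twist $A^\chi$ with
\[ A^\chi(L)=\{P\in A(\ol L)\mid sP=\chi(s)P\ \text{ for all } s\in G_L\}. \]
We put $A^d:=A^{\chi_d}$. All twists have the same $2$-torsion module. We write $\delta:A^\chi(L)\to H^1(L,A[2])$ for the Kummer map and $\Sel(A^\chi/L)$ for the $2$-Selmer group.

\medskip
\noindent
1.7. Dimensions of cycles are Krull dimensions, and intersection theory over $\oo$ is that of \cite{Fu}, Chapter 20. For a finite place $v$ and a $k$-variety $Y$, we put $Y_v:=Y\otimes k_v$. Effective zero-cycles of a given degree on $Y_v$ carry the topology of the $k_v$-points of a symmetric power. We often use that $k_v$ has only finitely many \'etale algebras of a given degree.

\section{Preliminaries on symbols}\label{sect2}

\subsection{Reduction modulo torsion}
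Put $\fC:=\CH^2(\cX)/\CH^2(\cX)_{\rm tors}$. We will use the following remark.
\begin{quote}
$(*)$ {\it Let $M\to M'$ be a homomorphism of torsion-free groups whose cokernel has finite exponent. If $M/2$ is finite, then so is $M'/2$.}
\end{quote}
Indeed $M\otimes\Q_2/\Z_2\to M'\otimes\Q_2/\Z_2$ is surjective, and $M/2$ is finite exactly when $M\otimes\Q_2/\Z_2$ is cofinitely generated.

\begin{lem}\label{tors}
$(1)$ The groups $\CH^2(\cX)/2^r$ are all finite if and only if $\fC/2$ is finite.

$(2)$ In proving this finiteness, one may enlarge $S$ and replace $k$ by a finite extension.
\end{lem}

\begin{proof}
By an argument of Bloch \cite{Bl} which rests on the Merkurjev--Suslin theorem \cite{MS}, the $2$-torsion of $\CH^2(\cX)$ is a subquotient of the finite group $H^3_{\text{\'et}}(\cX,\mu_2^{\otimes2})$; see \cite{SS1}, \S3.2. Hence $\CH^2(\cX)_{\rm tors}/2$ is finite, which gives (1). Enlarging $S$ divides $\CH^2(\cX)$ by the images of the Picard groups of finitely many closed fibers, and these groups are finitely generated. For a finite extension of $k$, apply $(*)$ to the push-forward map.
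\end{proof}

\subsection{Choice of the base field}\label{base}

\begin{lem}\label{weil}
Let $v$ be a place above $2$ and let $K/k_v$ be a finite extension with sufficiently large residue field. Then the sum map $C(K)^{3g+1}\to J(K)$ with base point $o$ is surjective. The same holds for $C'$.
\end{lem}

\begin{proof}
Let $\F_q$ be the residue field of $K$. For a non-trivial character $\psi$ of $J(\F_q)$, Weil's bound gives $|\sum_{x\in C(\F_q)}\psi(x-o)|\le(2g-2)\sqrt q$. So for large $q$ every element of $J(\F_q)$ is a sum of $2g+1$ points of $C(\F_q)$. For large $q$ there is also an $\F_q$-point at which the reduction of $C^g\to J$ is \'etale. Hence every element of $J(\F_q)$ is the image of an $\F_q$-point at which the reduction of $C^{3g+1}\to J$ is smooth. We conclude by Hensel's lemma.
\end{proof}

Put $V:=J[2]$, $V':=J'[2]$, $\Omega:=k(V,V')$ and $n:=2g'+1$. At a place of simple nodal reduction prime to $2$, the N\'eron model of the Jacobian has a connected semi-abelian closed fiber of toric rank one, and inertia acts on the $2$-torsion through a transvection. Recall that the transvections in $\Sp_{2g}(\F_2)$ are conjugate and generate it.

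By Krasner's lemma there is a totally imaginary finite extension of $k$ which splits completely at the two places in {\bf C2} and has large residue fields above $2$. It is linearly disjoint from $\Omega$, because the inertia groups above those two places generate $\Gal(\Omega/k)$. We replace $k$ by it.

Next, write $V=V_1\oplus\dots\oplus V_g$ as an orthogonal sum of planes, so that $\Sp(V_j)=\mathfrak S_3$. Identify $V'$ with the vectors of even weight in $\F_2^n$. Then $\mathfrak S_n$ is a subgroup of $\Sp(V')$, and its transpositions are transvections. We replace $k$ by the fixed field of $\mathfrak S_3^g\times\mathfrak S_n$. A place of $\Omega$ whose inertia group lies in this subgroup restricts to a place of the new base field which is unramified over the old one. By Lemma \ref{tors} we may thus assume the following in place of {\bf C1} and {\bf C2}, for the rest of the paper:
\begin{enumerate}
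\item[{\bf (K1)}] {\it $k$ is totally imaginary, and the conclusion of Lemma $\ref{weil}$ holds for all finite $K/k_v$ with $v\mid2$.}
\item[{\bf (K2)}] {\it $G:=\Gal(\Omega/k)=\mathfrak S_3^g\times\mathfrak S_n$.}
\item[{\bf (K3)}] {\it There are places $v_0,\dots,v_g\in S$ prime to $2$, at each of which one curve has simple nodal reduction and the other has good reduction. The inertia group of $v_j$ in $G$ is generated by a transposition, which lies in $\mathfrak S_n$ if $j=0$ and in the $j$-th factor $\mathfrak S_3$ if $j\ge1$.}
\end{enumerate}

\subsection{Symbols}
Let $\cJ$ and $\cJ'$ be the Jacobians of $\cC$ and $\cC'$. Let $\cP$ and $\cP'$ be the universal line bundles on $\cJ\times\cC$ and $\cJ'\times\cC'$, rigidified along $o$ and $o'$. With $p_1$ and $p_2$ the projections of $(\cJ\times\cJ')\times\cX$, we define
\[ \Phi:\CH_1(\cJ\times\cJ')\lra\fC,\qquad \xi\longmapsto p_{2*}\big(c_1(\cP)\,c_1(\cP')\cap p_1^*\xi\big). \]
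A point $(P,Q)\in J(L)\times J'(L)$ extends over $\oo_L$, and we put
\[ [P,Q]_L:=\Phi\big((P,Q)_*[\Spec(\oo_L)]\big),\qquad \langle P,Q\rangle:=\frac{[P,Q]_L}{[L:k]}\in\fC\otimes\Q. \]
The class $[P,Q]_L$ is the push-forward of $c_1(\cP_P)\,c_1(\cP'_Q)$ from $\cX\otimes\oo_L$ to $\cX$. Therefore $\langle P,Q\rangle$ is independent of $L$, and it defines a $G_k$-invariant bilinear pairing on $J(\ol k)\times J'(\ol k)$.

For a quadratic character $\chi$ of $G_L$ and points $P\in J^\chi(L)$, $Q\in J'^\chi(L)$, we put
\[ [P,Q]_L:=[L:k]\,\langle P,Q\rangle\in\tfrac12\fC. \]
For $F/L$ finite and $R\in J'^\chi(F)$, the invariance of the pairing gives the projection formula
\begin{equation}\label{proj}\tag{PF}
[P,N_{F/L}R]_L=[P,R]_F.
\end{equation}

\begin{defn}
For a finite place $v\in S$, let $\wt k_v$ be $k_v$ if $v\mid 2$, and the unramified extension of $k_v$ of degree $2^{2g}$ otherwise.
\begin{enumerate}
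\item A quadratic character $\chi$ of $G_L$ is {\rm permissible} if it becomes trivial over $L_w\wt k_v$ for every finite $v\in S$ and every place $w\mid v$ of $L$.
\item $\fA\subset\frac12\fC$ is the subgroup generated by $\fC$ and the symbols $[P,Q]_L$ attached to permissible characters.
\item A triple $(\chi,P,Q)$ as above is {\rm good} if $\chi$ is unramified outside $S_L$, and if for every finite $w\in S_L$ the character $\chi$ is trivial at $w$, $P\in2J(L_w)$ and $Q\in2J'(L_w)$.
\end{enumerate}
\end{defn}

\noindent
A permissible character stays permissible over finite extensions.

\begin{lem}\label{gen}
If the symbols attached to permissible characters generate a finite subgroup of $\fA/2$, then $\fC/2$ is finite.
\end{lem}

\begin{proof}
By $(*)$ applied to $2:\fA\to\fC$, it is enough to show that $\fC$ is generated by a finitely generated group and the symbols with $\chi=1$.

Let $\gamma\subset\cX$ be a vertical integral curve. Choose an integral surface in $\cX$, flat over $\oo$, which contains $\gamma$ and is regular at its generic point. Its normalization lies over some $\oo_L$ with geometrically irreducible generic fiber. Almost all closed fibers are irreducible, and these have torsion classes since $\Pic(\oo_L)$ is finite. Take a function of order $1$ along $\gamma$ and of order $0$ along all other components of reducible fibers. Its divisor shows that $\gamma$ is equivalent to a horizontal cycle modulo torsion.

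For a point $(x,x')\in C(L)\times C'(L)$, we have in $\fC$
\[ [x-o,x'-o']_L=(x,x')-(x,o')-(o,x')+(o,o'). \]
The last three terms lie in the image of $\Pic(\cC)\oplus\Pic(\cC')$, which is finitely generated by the Mordell--Weil theorem.
\end{proof}

\subsection{Local Kummer images}
The following facts are standard (cf.\ \cite{MR}, \cite{HS}).

\begin{lem}\label{kum}
Let $A$ be an abelian variety over a $p$-adic field $K$ with $p\ne2$.
\begin{enumerate}
\item If the geometric component group of the N\'eron model has odd order, then $\delta(A(K))=H^1_\ur(K,A[2])$.
\item If $A$ has good reduction and $\chi$ is ramified, then $A^\chi(K)$ is the direct sum of $A(K)[2]$ and a pro-$p$ group, and $\delta(A^\chi(K))\cap H^1_\ur(K,A[2])=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The group $A(K^\ur)$ is $2$-divisible, so the Kummer classes are unramified. Both groups in the statement have the same order as $A(K)[2]$.

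(2) Inertia acts trivially on the reduction, so a point of $A^\chi(K)$ reduces to a $2$-torsion point. This gives the decomposition. Since $A[4]$ is unramified, the class $\delta(x)$ of $x\in A(K)[2]$ takes the value $x$ on any element $s$ of inertia with $\chi(s)=-1$.
\end{proof}

\section{Divisibility of good symbols}\label{sect3}

\subsection{Statement of the result}\label{sect3.1}

\begin{thm}\label{div}
Assume {\bf TS}. Let $L/k$ be an extension of odd degree which is linearly disjoint from $\Omega$, and let $(\chi,P,Q)$ be a good triple over $L$. Then $[P,Q]_L\in2\fA$.
\end{thm}

We reduce this theorem to two propositions. Put $A:=J^\chi$ and $B:=J'^\chi$. These abelian varieties have good reduction outside $S_L$, and they are isomorphic to $J$ and $J'$ at the places in $S_L$. During the proof $L$ will be replaced by finite extensions, while $A$ and $B$ stay the same.

We say that $L$ is {\it marked} if it is linearly disjoint from $\Omega$ and is given places $w_j\mid v_j$ $(0\le j\le g)$ of odd ramification index. The inertia group of $w_j$ in $G$ is then as in (K3), and the component groups of $A$ and $B$ at $w_j$ have odd order. The conjugates of these inertia groups generate $G$. Hence
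\begin{quote}
$(**)$ {\it every non-trivial subextension of $\Omega L/L$ is ramified at some $w_j$.}
\end{quote}
Put $S_L^\circ:=S_L\setminus\{w_0,\dots,w_g\}$.

Fix a marked field $L$ and an index $i\in\{1,\dots,g\}$. Let $L_3$ be the cubic extension of $L$ generated by a non-zero point of $V_i$, and put $W:=V_i\otimes V'$. The augmentation and the sum map give $\F_2[V_i\setminus0]=\F_2\oplus V_i$. By Shapiro's lemma we get
\[ H^1(L_3,V')=H^1(L,V')\oplus H^1(L,W), \]
and likewise over the completions of $L$. The first projector is ${\rm res}\circ{\rm cor}$, which preserves Kummer images. For $d\in L^\times$ we thus obtain local conditions on $W$ and a decomposition
\[ \Sel(B^d/L_3)=\Sel^d(V')\oplus\Sel^d(W),\qquad \Sel^d(V')=\Sel(B^d/L). \]
We also put $\Sel^d(V):=\Sel(A^d/L)$.

\begin{lem}\label{par}
Assume {\bf TS}. For any quadratic twist of $A$ over $L$, and any quadratic twist of $B$ over $L$ or $L_3$, the dimension of the $2$-Selmer group has the same parity as the rank. In particular, if this dimension is $1$, then the rank is $1$ and the Selmer group consists of Kummer classes.
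\end{lem}

\begin{proof}
There is no non-zero rational $2$-torsion point. The symmetric line bundles inducing the principal polarization correspond, compatibly with the Galois action, to the quadratic forms refining the Weil pairing. The group $G$ fixes such forms: on $V_j$ take the form equal to $1$ on all non-zero vectors, and on $V'$ take half the weight. So the polarization comes from a line bundle over the ground field, and the Cassels--Tate pairing is alternating by a theorem of Tate (see \cite{PS}). A twist becomes isomorphic to $J$ or $J'$ over a quadratic extension, so the $2$-primary part of its $\Sha$ is finite by {\bf TS}. Hence $\Sha[2]$ has even dimension.
\end{proof}

Fix in addition two non-zero classes
\[ \alpha\in H^1(L,V_i)\subset H^1(L,V),\qquad b\in\Sel(B/L), \]
where $\alpha$ is trivial at the places in $S_L$ and unramified elsewhere. We call $d\in L^\times$ {\it admissible} if
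\begin{itemize}
\item $d$ is a square at the places in $S_L^\circ$, and $\chi_d$ is unramified at $w_0,\dots,w_g$;
\item $\alpha$ and $b$ are locally trivial wherever $\chi_d$ is ramified.
\end{itemize}
The element $1$ is admissible. For admissible $d$, Lemma \ref{kum}\,(1) shows that $\alpha\in\Sel^d(V)$ and $b\in\Sel^d(V')$.

\begin{prop}\label{shrink}
$(1)$ There is an admissible non-square $d$ with $\Sel^d(V')=\langle b\rangle$.

$(2)$ If $\dim\Sel^{d_0}(W)$ is even for some admissible $d_0$, then there is an admissible $d$ with
\[ \Sel^d(V)=\langle\alpha\rangle,\qquad\Sel^d(V')=\langle b\rangle,\qquad\Sel^d(W)=0. \]
\end{prop}

\begin{prop}\label{norm}
Assume {\bf TS}, and let $d$ be as in Proposition $\ref{shrink}\,(2)$. The $V_i$-torsor of class $\alpha$ is the spectrum of a quartic field $F/L$, and there is a point $R\in B^d(F)$ with $\delta(N_{F/L}R)=b$.
\end{prop}

\noindent
These propositions are proved in \S\ref{sect3.3} and \S\ref{sect3.4}.

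\subsection{Proof of Theorem \ref{div}}
By a {\it datum of level $l$} we mean a marked field $L$ with points $P\in A(L)$ and $Q\in B(L)$, such that $\delta(P)$ is trivial at the places in $S_L$ and no degree $[L_{w_j}:k_{v_j}]$ is divisible by $2^{l+1}$. Since the given field has odd degree, the given triple defines a datum of level $0$.

For a datum, write $\delta(P)=a_1+\dots+a_g$ with $a_j\in H^1(L,V_j)$, and put $b:=\delta(Q)$. Each $a_j$ is trivial at $S_L$ and unramified elsewhere. If $\delta(P)=0$ or $b=0$, then $[P,Q]_L\in2\fA$ by bilinearity, and we stop. So it is enough to prove the following for $i=1,\dots,g$:
\begin{quote}
{\it A datum of level $2i-2$ with $a_1=\dots=a_{i-1}=0$ can be replaced, without changing its symbol modulo $2\fA$, by a datum of level $2i$ with $a_1=\dots=a_i=0$ or with $b=0$.}
\end{quote}
We may assume that $\alpha:=a_i$ and $b$ are non-zero.

\smallskip
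{\it The basic move} (cf.\ \cite{Kr}). Let $d$ be admissible with $\Sel^d(V')=\langle b\rangle$, and let $P^-\in A^d(L)$ be a point with $\delta(P^-)\in\{0,\alpha\}$. Put $M:=L(\sqrt d)$. It is linearly disjoint from $\Omega$ by $(**)$, and we mark it by any places above the $w_j$.

Suppose first that $d$ is not a square. By Lemma \ref{par} there is $Q^-\in B^d(L)$ with $\delta(Q^-)=b$. The point $Q+Q^-\in B(M)$ has trivial Kummer class, so $Q+Q^-=2Q'$ with $Q'\in B(M)$. By Galois invariance we have $\langle P,Q^-\rangle=\langle P^-,Q\rangle=0$. Hence
\begin{equation}\label{move}\tag{M}
[P+P^-,Q']_M=[P,Q]_L+[P^-,Q^-]_L.
\end{equation}
If $d$ is a square, then \eqref{move} holds with $Q^-=Q'=Q$. In both cases $(M,P+P^-,Q')$ is a datum whose level is higher by one.

\smallskip
{\it Adjusting the parity.} Suppose that $\dim\Sel^{d}(W)$ is odd for every admissible $d$. Take $d$ as in Proposition \ref{shrink}\,(1), and apply the basic move with $P^-=0$. The symbol does not change. By Lemma \ref{par},
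\[ \dim\Sel^{d'}(W)\equiv\rk B^{d'}(L_3)-\rk B^{d'}(L)\pmod 2 \]
for any $d'$. The rank over a quadratic extension is the sum of the ranks of the two twists. So $\dim\Sel^1(W)$, computed over $M$, is congruent to $\dim\Sel^1(W)+\dim\Sel^d(W)$, computed over $L$, and this sum is even. We may therefore assume that the datum has level $2i-1$, that $\alpha$ and $b$ are non-zero, and that Proposition \ref{shrink}\,(2) applies.

\smallskip
{\it Removing $a_i$.} Take $d$ as in that proposition. The character $\chi\chi_d$ is trivial at $S_L^\circ$ and unramified at the $w_j$. It is permissible because $2i-1<2g$. By Lemma \ref{par} there is $P^-\in A^d(L)$ with $\delta(P^-)=\alpha$. Apply the basic move to it.

Let $F$ and $R$ be as in Proposition \ref{norm}. Then $P^-=2P_1$ with $P_1\in A^d(F)$, and $Q^-=N_{F/L}R+2Q_1$ with $Q_1\in B^d(L)$. By \eqref{proj},
\[ [P^-,Q^-]_L=2[P_1,R]_F+2[P^-,Q_1]_L\in2\fA. \]
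So by \eqref{move} the symbol is unchanged modulo $2\fA$. The Kummer class of $P+P^-$ is the restriction of $a_{i+1}+\dots+a_g$, as required. \qed

\subsection{Proof of Proposition \ref{shrink}}\label{sect3.3}
Let $d$ be admissible. An {\it auxiliary prime} for $d$ is a principal prime ideal $\fl=(\lambda)$ of the integer ring of $L$ with the following properties: $\fl\notin S_L$, the character $\chi_d$ is unramified at $\fl$, and $\lambda$ is a square at the places in $S_L^\circ$ and wherever $\chi_d$ is ramified. If $\gamma\in G$ is a Frobenius element at $\fl$, we identify $H^1_\ur(L_\fl,M)$ with $M/(\gamma-1)M$ for a $G$-module $M$.

\begin{lem}\label{lower}
Let $\fl=(\lambda)$ be an auxiliary prime for $d$, and let $M$ be $V$, $V'$ or $W$. If the localization $\Sel^d(M)\to M/(\gamma-1)M$ is surjective, then $\Sel^{d\lambda}(M)$ is its kernel.
\end{lem}

\begin{proof}
By Lemma \ref{kum}\,(1), the local conditions for $d$ and $d\lambda$ agree away from $\fl$. For $W$ we use here that $L_3/L$ is unramified at $w_0$. So the kernel lies in $\Sel^{d\lambda}(M)$.

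Conversely let $c\in\Sel^{d\lambda}(M)$. The local conditions are isotropic for the Tate pairing. By global reciprocity, $c_\fl$ is orthogonal to the image of $\Sel^d(M)$, which is $H^1_\ur(L_\fl,M)$. This subgroup is its own annihilator, so $c_\fl$ is unramified. Then $c_\fl=0$ by Lemma \ref{kum}\,(2).
\end{proof}

\begin{lem}\label{cheb}
Let $c_s\in H^1(L,M_s)$ be finitely many classes, with each $M_s$ among $V_1,\dots,V_g,V',W$. Suppose that the classes with the same module are linearly independent. Let $\gamma\in G$ and $x_s\in M_s/(\gamma-1)M_s$. Then there is an auxiliary prime for $d$ with Frobenius element $\gamma$ at which each $c_s$ is unramified with value $x_s$.
\end{lem}

\begin{proof}
The listed modules are non-trivial, absolutely irreducible and pairwise non-isomorphic. Each of them has $H^1(G,M)=0$. For $V_j$ and $W$ this holds because a normal subgroup of order $3$ has no non-zero invariants. For $V'$ it follows from $\F_2^n=\F_2\oplus V'$ and Shapiro's lemma, since $H^1(\mathfrak S_n,\F_2)$ and $H^1(\mathfrak S_{n-1},\F_2)$ both have order $2$.

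Put $M:=\bigoplus M_s$. Cocycles representing the $c_s$ give a homomorphism $G_L\to M\rtimes G$. It is surjective. Indeed, otherwise the image of $G_{\Omega L}$ would be a proper submodule of $M$. Then a non-trivial combination of classes with the same module would vanish on $G_{\Omega L}$, and so it would be zero.

Let $L'/L$ be the extension cut out by this homomorphism. Since $M_G=0$, its maximal abelian subextension lies in $\Omega L$. By $(**)$, $L'$ is linearly disjoint from every ray class field whose modulus is prime to the $w_j$. Take a large modulus supported on the finite places at which $\lambda$ has to be a square, and apply the Chebotarev density theorem to the compositum.
\end{proof}

We now describe three operations on an admissible $d$. Each replaces $d$ by $d\lambda$, where $(\lambda)$ is given by Lemma \ref{cheb}. We always include $\alpha$ and $b$ among the classes $c_s$, with value $0$, so that $d\lambda$ is admissible. The effect on the Selmer groups is read off from Lemma \ref{lower}. Let $\omega\in\mathfrak S_3$ have order $3$.

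\smallskip
(a) Suppose that $\dim\Sel^d(W)\ge2$. Take $\gamma=(\omega,\dots,\omega;\sigma)$ with $\sigma$ a $3$-cycle. Then $W/(\gamma-1)W$ has dimension $2$. Send two independent elements of $\Sel^d(W)$ to a basis of it. The dimension of $\Sel^d(W)$ drops by $2$.

\smallskip
(b) Suppose that there is $c\in\Sel^d(V)$ outside $\langle\alpha\rangle$. Then some component $c_j\in H^1(L,V_j)$ lies outside $\langle\alpha\rangle$. Let $\gamma$ be a transposition in the $j$-th factor and $\omega$ in the other factors $\mathfrak S_3$. Let its component in $\mathfrak S_n$ be trivial if $j\ne i$, and an $n$-cycle if $j=i$. Then $V/(\gamma-1)V=V_j/(\gamma-1)V_j$ is a line. We have $W^\gamma=0$; for $j=i$ this is because $\gamma^2$ acts on $W$ through an $n$-cycle on $V'$. Give $c_j$ the non-zero value. The dimension of $\Sel^d(V)$ drops by $1$, and $\Sel^d(W)$ is unchanged.

\smallskip
(c) Suppose that there is $c\in\Sel^d(V')$ outside $\langle b\rangle$. Take $\gamma=(\omega,\dots,\omega;\sigma)$, where $\sigma$ has cycle type $(1,n-1)$ or $(2,n-2)$ and order prime to $3$. Then $V'/(\gamma-1)V'$ is a line. A power of $\gamma$ equals $(\omega,\dots,\omega;1)$, so $V^\gamma=W^\gamma=0$. Give $c$ the non-zero value. The dimension of $\Sel^d(V')$ drops by $1$, and the other two Selmer groups are unchanged.

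\smallskip
To prove (1), start from $d=\lambda$, where $(\lambda)$ is an auxiliary prime for $1$ at which $\alpha$ and $b$ vanish, and repeat (c). The result is not a square, because it still has odd order at $(\lambda)$. To prove (2), start from $d_0$ and repeat first (a), then (b), and finally (c), each as long as possible. \qed

\subsection{Proof of Proposition \ref{norm}}\label{sect3.4}
Let $T$ be the set of the four geometric points of the torsor. By the proof of Lemma \ref{cheb}, $G_L$ acts on $T$ through the whole affine group, so $F$ is a field.

Let $u\in V_i$ be the point generating $L_3$. The image of $\alpha$ in $H^1(L_3,V_i/\langle u\rangle)$ is a quadratic character $\varepsilon$. Decomposing $\Q[T]$ under the translations by $V_i$, we find $\Q[T]=\Q\oplus{\rm Ind}_{L_3}^L\varepsilon$. Hence
\[ \rk B^d(F)=\rk B^d(L)+\rk (B^{d})^\varepsilon(L_3). \]
The character $\varepsilon$ is unramified everywhere, and it is trivial above $S$ and wherever $\chi_d$ is ramified. By Lemma \ref{kum}\,(1), the Selmer group of $(B^d)^\varepsilon$ over $L_3$ equals $\Sel(B^d/L_3)$, which has dimension $1$. By Lemma \ref{par} both ranks on the right are $1$. So $\Sigma:=\delta(B^d(F))$ has dimension at least $2$.

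The corestriction maps $\Sigma$ into $\Sel^d(V')=\langle b\rangle$. Suppose that it is zero on $\Sigma$. Put $M:=\F_2[T]\otimes V'$, so that $H^1(F,V')=H^1(L,M)$, and let $M_0$ be the kernel of the augmentation $M\to V'$. The sum of an even number of points of $T$ is a well-defined vector of $V_i$. This gives an exact sequence
\[ 0\lra V'\lra M_0\lra W\lra0. \]
Let $c\in\Sigma$. It comes from a class in $H^1(L,M_0)$, whose image in $H^1(L,W)$ we call $\ol c$. Every finite place $w$ of $L$ is of one of the following two kinds.
\begin{enumerate}
\item[(i)] $\alpha$ is trivial at $w$. Then $F\otimes L_w=L_w\times(L_3\otimes L_w)$, and $\ol c_w$ is the $W$-part of the second component of $c_w$.
\item[(ii)] $w\notin S_L$, and $\chi_d$ and $T$ are unramified at $w$. Then all local conditions at $w$ are the unramified ones.
\end{enumerate}
In both cases $\ol c$ satisfies the local condition at $w$. So $\ol c\in\Sel^d(W)=0$, and $c$ is the restriction of a class $c'\in H^1(L,V')$. In case (i), $c'_w$ is the first component of $c_w$. In case (ii), $c'_w$ is unramified. Hence $c'\in\Sel^d(V')=\langle b\rangle$. It follows that $\dim\Sigma\le1$, a contradiction. The proposition and Theorem \ref{div} are now proved. \qed

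\section{Finiteness of a Chow group modulo $2$}\label{sect4}

\subsection{A quotient variety and the key lemma}\label{sect4.1}
Put $\cZ:=\cJ\times\cJ'\times\P^1$, and let $\pi:\cZ\to\cY$ be the quotient by the involution
\[ (P,Q,t)\longmapsto(-P,-Q,-t). \]
The fixed locus is finite over $\oo$. Let $\cU\subset\cY$ be the complement of its image. We write $Z$, $Y$, $U$ for the generic fibers, and put
\[ m:=\dim Y=g+g'+1,\qquad N:=2^{2g+2g'+1}. \]
Define $\rho:Z\to Y$ by $\rho(P,Q,t):=\pi(2P,2Q,t)$. The map $\pi$ is \'etale of degree $2$ over $\cU$, and $\rho$ is \'etale of degree $N$ over $U$. We fix very ample line bundles $\O(1)$ on $\cY$ and on $\cY\times\P^1$. After enlarging $S$, we also fix a section $\sigma$ of $\O(1)$ on $\cY$ which has no zero outside $\cU$.

The map $\Phi$ induces a map $\CH_1(\cZ)\to\fC$. By bilinearity it kills the components of the fixed locus, so it factors through $\CH_1(\pi^{-1}\cU)$. We put
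\[ \Psi:=\tfrac12\,\Phi\circ\pi^*:\CH_1(\cY)\lra\CH_1(\cU)\lra\tfrac12\fC. \]
A point of $U$ with values in an \'etale $k$-algebra defines a zero-cycle on $U$, and by taking its closure a class in $\CH_1(\cY)$. For a field $L$ and $y\in U(L)$, the fiber $\pi^{-1}(y)$ defines a quadratic character $\chi_y$. If $y=\pi(P,Q,t)$, then $P$ and $Q$ are $L$-points of the twists by $\chi_y$, and for $L/k$ finite we have
\[ \Psi(y)=[P,Q]_L. \]
Let $\Theta$ be the quotient of $\CH_1(\cY)$ by its torsion and by the multiples of $N$. Since $4\mid N$, a cycle which is zero in $\Theta$ is sent by $\Psi$ into $2\fC\subset2\fA$.

\begin{defn}
Let $v$ be a finite place of $k$.
\begin{enumerate}
\item Let $K/k_v$ be a finite extension. A point $y\in U(K)$ is {\rm good} if either $v\in S$ and $y\in\rho(Z(K))$, or $v\notin S$ and $\chi_y$ is unramified. A point with values in an \'etale $k_v$-algebra is {\rm good} if it is good on each factor.
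\item A point $\zeta\in U(E)$ with values in an \'etale $k_v$-algebra $E$ is {\rm balanced} if $E=E'\times E''$, where $\zeta$ is good on $E'$ and the zero-cycle on $U_v$ defined by $\zeta|_{E''}$ is divisible by $N$.
\end{enumerate}
\end{defn}

\noindent
Goodness is preserved by extensions of $K$, and it is locally constant on $U(K)$ by Krasner's lemma. The points of $U(K)$ in $\rho(Z(K))$ are good for every $v$. For $v\notin S$, so are the points which extend to $\cU$ over the integer ring of $K$. A point over a number field which is good at every finite place gives a good triple $(\chi_y,P,Q)$.

\begin{keylem}\label{key}
Let $S_1\supset S$ be a finite set of places. For $j\geq1$, let $E_j$ be an \'etale $k$-algebra of fixed degree $\nu$, and let $\zeta_j\in U(E_j)$ be good outside $S_1$. For each finite $v\in S_1$, suppose that there are isomorphisms $E_j\otimes k_v\simeq E_v$ under which $\zeta_j$ converges to a balanced point $\zeta_v\in U(E_v)$.

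Then for each large $j$ there are a finite extension $L/k$ and a point $y\in U(L)$ such that $L$ is linearly disjoint from $\Omega$, $[L:k]\equiv-\nu\pmod N$, $y$ is good at every finite place, and $\zeta_j+y=0$ in $\Theta$.
\end{keylem}

\noindent
We postpone the proof to \S\ref{sect5}. In the rest of this section we deduce Theorem \ref{main2} from it.

The following notation for vertical cycles is used here and in \S\ref{sect5}. Let $v\notin S$, let $D$ be a smooth proper curve in $U_v$ or in $U_v\times\P^1$, and let $s$ be a non-zero rational section of $\O(e)|_D$. Take the divisor of $s$ on the closure of $D$ in the model. We write $\partial_vs$ for the image in $\Theta$ of its vertical part. For $v\in S$ we put $\partial_v:=0$.

The map $\partial_v$ is a combination of finitely many valuations lying over $v$. So it turns products into sums, and it is locally constant on the non-zero elements of a finite-dimensional space of sections. If $D$ and $s$ are defined over $k$ and $N\mid e$, then
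\begin{equation}\label{vert}\tag{V}
\dv(s)+\sum\nolimits_v\partial_vs=0\quad\text{in }\Theta.
\end{equation}
If $D$ is a geometrically connected curve over $k$ whose closure is smooth at $v$, then $\partial_v=0$. Indeed the fiber at $v$ is irreducible, and its class is torsion.

\subsection{Proof of Theorem \ref{main2}, Step 1}
Let $v\in S$ be a finite place. A {\it standard cycle} on $U_v$ is a zero-cycle cut out on $Y_v$ by sections $s_1,\dots,s_m$ of positive powers of $\O(1)$, where the common zeros of $s_1,\dots,s_{m-1}$ form a curve contained in $U_v$ and the degree of $s_m$ is divisible by $N$. Let $\varGamma_v$ be the quotient of the group of zero-cycles on $U_v$ by the standard cycles and the multiples of $N$.

We use two finiteness theorems over a finite extension of $\Q_p$.
\begin{enumerate}
\item[{\bf (L1)}] {\it If $p\neq2$, then $\CH_0/2$ is finite for every smooth projective variety.} This is the theorem of Saito--Sato \cite{SS2}, combined with Gabber's alterations of odd degree; see \cite{CT2}.
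\item[{\bf (L2)}] {\it For any $p$, the group $\CH_0/2$ is finite for a product of smooth projective curves with rational points and good ordinary reduction.} By Raskind--Spiess \cite{RS}, Theorem 1.1, the Albanese kernel is the direct sum of a finite group and a divisible group. The groups of points of the Jacobians are finite modulo $2$.
\end{enumerate}

\begin{lem}\label{locfin}
The points $y\in U(K)$, with $K/k_v$ finite and $\chi_y$ trivial over $K\wt k_v$, generate a finite subgroup of $\varGamma_v$.
\end{lem}

\begin{proof}
First let $h$ be a non-zero function on an integral proper curve $D\subset U_v$. General sections $s_1,\dots,s_{m-1}$ of large degree vanishing on $D$ cut out a curve in $U_v$ which contains $D$ with multiplicity one. Consider the function on this curve which is $h$ on $D$ and $1$ on the other components. It is a quotient $s/s'$ of sections of degree divisible by $N$ which vanish on no component. So $\dv(h)$ is a difference of two standard cycles.

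Now let $y$ be as in the statement. Then $\chi_y$ is the restriction of a quadratic character $\eta$ of $\Gal(\wt k_v/K_0)$, where $K_0:=K\cap\wt k_v$. So $y$ lifts to a $K$-point of the twist $Z^\eta$ of $Z\otimes K_0$. There are only finitely many pairs $(K_0,\eta)$.

Let $Z^\eta_\circ$ be the complement of the finite fixed locus in $Z^\eta$. The group $\CH_0(Z^\eta)$ is the quotient of the group of zero-cycles on $Z^\eta_\circ$ by the divisors of functions on proper curves in $Z^\eta_\circ$. This follows from the exactness of the Gersten complex for the semi-local ring at the fixed locus \cite{Qu}. By the first paragraph, push-forward defines a map $\CH_0(Z^\eta)/N\to\varGamma_v$, and its image contains the class of $y$.

It remains to see that $\CH_0(Z^\eta)/N$ is finite. For $v\nmid2$ this is (L1). For $v\mid2$ we have $Z^\eta=Z_v$, and $\CH_0(Z_v)=\CH_0(J_v\times J'_v)$. By (K1) this group is a quotient of $\CH_0(C_v^{3g+1}\times C_v'^{\,3g'+1})$, and (L2) applies by {\bf C3}.
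\end{proof}

\subsection{Proof of Theorem \ref{main2}, Step 2}

\begin{lem}\label{glob}
Let $I$ be a standard cycle on $U_v$ for a finite place $v\in S$. There is a sequence of effective zero-cycles $I_j$ on $U$ with the following properties.
\begin{enumerate}
\item The closure of $I_j$ lies in $\cU$, and $I_j=0$ in $\Theta$.
\item $I_j$ converges to $I$ at $v$. At every other finite place $v'\in S$ it converges to a cycle on $U_{v'}$ which is divisible by $N$.
\end{enumerate}
\end{lem}

\begin{proof}
At each $v'$ choose a standard cycle, with the same degrees as $I$, whose last section is an $N$-th power. Let $Ne$ be the degree of the last section.

Approximate the first $m-1$ sections, at all finite places of $S$, by general sections over $k$. They cut out a smooth geometrically connected curve $D\subset U$. Let $S'$ be the finite set of places outside $S$ at which the closure of $D$ is not smooth or is not contained in $\cU$. For $u\in S'$ choose an integral section $\tau_u$ of $\O(e)$ which is congruent to $\sigma^e$ modulo $u$ and is not identically zero on $D$.

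Now choose $s_m$ over $k$ close to the given last sections at $S$, and close to $\tau_u^N$ at each $u\in S'$. The closure of $\dv(s_m|_D)$ lies in $\cU$, and $\partial_us_m=0$ for all $u$. So this divisor is zero in $\Theta$ by \eqref{vert}. Taking better and better approximations at $S$ gives the sequence.
\end{proof}

\subsection{Proof of Theorem \ref{main2}, Step 3}
Let $\fB$ be the free abelian group on the quadruples $y=(L,t,P,Q)$ of the following kind: $L/k$ is finite, $t\in\ol k{}^\times$, the element $d:=t^2$ is an algebraic integer of $L$, $\chi_d$ is permissible, $P\in J^d(L)$ and $Q\in J'^d(L)$. We regard $y$ as the point $\pi(P,Q,t)\in U(L)$. The image of $\Psi:\fB\to\fA$ contains all symbols attached to permissible characters. By Lemmas \ref{tors} and \ref{gen}, it is enough to find a subgroup of finite index in $\fB$ which $\Psi$ sends into $2\fA$.

Fix odd integers $\mu_j$ which tend to $1$ in $\Z_2$ and to $0$ in $\Z_p$ for every odd $p$. Put $y^{(j)}:=(L,t,\mu_jP,\mu_jQ)$. Then
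\[ \Psi(y^{(j)})=\mu_j^2\,\Psi(y)\equiv\Psi(y)\pmod{2\fA}. \]
The points of an abelian variety over a local field form a profinite group. So at each finite place $w$ of $L$, the points $y^{(j)}$ converge to a point $y_w\in U(L_w)$ with the same character $\chi_d$. We use these limits to define two homomorphisms on $\fB$.

The first one is
\[ \beta_1:\fB\lra\bigoplus_{v\in S,\ v\text{ finite}}\varGamma_v,\qquad y\longmapsto\Big(\sum_{w\mid v}y_w\Big)_v. \]
Its image is finite by Lemma \ref{locfin}.

For the second, let $\varLambda$ be the \'etale $k$-algebra with spectrum $J[2]\times J'[2]$. The image of $J[2]\times J'[2]\times{\mathbb G}_m$ in $U$ is the curve
\[ \varDelta=\Spec(\varLambda[x,x^{-1}]),\qquad x=t^2. \]
By bilinearity, $\Psi$ vanishes on the points of $\varDelta$. If $w\notin S_L$ and $\chi_d$ is ramified at $w$, then $y_w\in\varDelta(L_w)$ by Lemma \ref{kum}\,(2), and its coordinate $d$ has positive valuation. Hence, for each prime $\fp$ of the ring $\oo_\varLambda$ of $S$-integers of $\varLambda$, these points $y_w$ define a divisor on $\varDelta\otimes_\varLambda\varLambda_\fp$. It is the divisor of a monic integral polynomial $u_\fp(x)$ whose roots are non-zero non-units. Almost all $u_\fp$ equal $1$. Put
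\[ {\mathfrak a}(y):=\prod_\fp\fp^{\,{\rm ord}_\fp u_\fp(0)}. \]
Let ${\rm Cl}$ be the group of fractional ideals of $\oo_\varLambda$ modulo those generated by an element which is an $N$-th power at all places above $S$. It is finite. Let $\beta_2:\fB\to{\rm Cl}$ send $y$ to the class of ${\mathfrak a}(y)$.

Theorem \ref{main2} is now reduced to the following.

\begin{prop}
If $z\in\fB$ satisfies $\beta_1(z)=0$ and $\beta_2(z)=0$, then $\Psi(z)\in2\fA$.
\end{prop}

\begin{proof}
The common kernel has finite index, so it is generated by its effective elements. We may assume that $z$ is effective, and we regard it as a point with values in an \'etale algebra. Define $z^{(j)}$, $u_\fp$ and ${\mathfrak a}(z)$ by taking sums and products. Let $S_1$ consist of $S$ and the places below those at which some character occurring in $z$ is ramified. We add three cycles to $z^{(j)}$.

\smallskip
(i) Since $\beta_1(z)=0$, the limit cycle of $z^{(j)}$ at each finite $v\in S$ becomes divisible by $N$ after adding finitely many standard cycles. Apply Lemma \ref{glob} to each of them, for all such $v$. Let $I_j$ be the sum of the resulting cycles.

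\smallskip
(ii) We cancel the ramified points by approximating polynomials, as in Salberger's method \cite{Sa1}. Since $\beta_2(z)=0$, the ideal ${\mathfrak a}(z)^{N-1}$ has a generator $\lambda\in\oo_\varLambda$ which is an $N$-th power at the places above $S$. Take a multiple $l$ of $N$ greater than all the numbers $(N-1)\deg u_\fp$. For the finite places $\fp$ of $\varLambda$ above $S_1$, put
\[ f_\fp:=\begin{cases}\big(x^{l/N}+\lambda^{1/N}\big)^N&\text{if $\fp$ lies above $S$,}\\[2pt]
u_\fp^{N-1}\cdot\big(x^{\,l-(N-1)\deg u_\fp}+\lambda\,u_\fp(0)^{1-N}\big)&\text{otherwise.}\end{cases} \]
These polynomials are monic of degree $l$ with constant term $\lambda$. In the second case the roots of the last factor are units. By strong approximation, with no condition at the infinite places, there are monic polynomials $f_j\in\oo_\varLambda[x]$ of degree $l$ with constant term $\lambda$ which converge to $f_\fp$ at each such $\fp$. Let $r_j$ be the divisor of $f_j$ on $\varDelta$. Outside $S_1$ the roots of $f_j$ are units, so $r_j$ is good there.

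\smallskip
(iii) Put $y_0:=\pi(0,0,1)\in U(k)$. It is good everywhere, and $\Psi(y_0)=0$.

\smallskip
Let $\zeta_j\in U(E_j)$ be the union of $z^{(j)}$, $I_j$, $r_j$ and $y_0$, where the points of a cycle are repeated according to their multiplicities. It is good outside $S_1$, and $\Psi(\zeta_j)\equiv\Psi(z)\pmod{2\fA}$. Pass to a subsequence along which $E_j\otimes k_v$ is a fixed algebra $E_v$ for each finite $v\in S_1$. By the compactness of $Y(E_v)$ we may also assume that $\zeta_j$ converges to a point $\zeta_v$. By construction $\zeta_v$ lies in $U(E_v)$.

We check that $\zeta_v$ is balanced. For $v\in S$, let $E'$ be the factor given by $y_0$. The remaining cycle is divisible by $N$ by (i) and (ii). In particular the degree of $E_j$ is odd.

For $v\in S_1\setminus S$, let $E''$ consist of the ramified factors coming from $z$, together with the factors coming from $r_j$ on which the limit of $x$ is not a unit. The corresponding cycle is $N\sum_{\fp\mid v}\dv(u_\fp)$. The other factors coming from $z$ or $r_j$ have unramified characters. Those coming from $I_j$ are limits of integral points of $\cU$. So all these factors are good.

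Key Lemma \ref{key} now gives an extension $L/k$ of odd degree, linearly disjoint from $\Omega$, and an everywhere good point $y\in U(L)$ with $\Psi(\zeta_j)+\Psi(y)\in2\fA$. By Theorem \ref{div} we have $\Psi(y)\in2\fA$. Hence $\Psi(z)\in2\fA$.
\end{proof}

\section{Proof of the key lemma}\label{sect5}

Put $\cH:=\cY\times\P^1$ and $U':=U\times\P^1$, and let $H$ be the generic fiber of $\cH$. A closed point $p$ of $U'_v$ is called good if the induced point of $U(k_v(p))$ is good. We will place $\zeta_j$ on a curve in $U'$ and move it in a linear system. The extra factor $\P^1$ ensures that the limit of $\zeta_j$ still lies on a smooth curve.

\subsection{Good sections}
Let $v$ be a finite place, let $D\subset U'_v$ be a smooth proper connected curve, and let $\Xi$ be an effective divisor on $D$. A non-zero section $s$ of $\O(Ne)|_D$ is called {\it good for $(D,\Xi)$} if $\partial_vs=0$ and $\dv(s)-\Xi$ is an effective divisor supported on good points.

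\begin{lem}\label{merge}
The following conditions are equivalent.
\begin{enumerate}
\item[(a)] There is a good section for $(D,\Xi)$ in some degree $Ne$.
\item[(b)] $\Xi+\Xi'=N\Xi''+\dv(h)$, where $\Xi'$ and $\Xi''$ are divisors, $\Xi'$ is supported on good points, and $h$ is a function with $\partial_vh=0$.
\item[(c)] There is a good section for $(D,\Xi)$ in degree $Ne$ for every large $e$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a)$\Rightarrow$(b), divide the section by the $N$-th power of a rational section of $\O(e)$. The implication (c)$\Rightarrow$(a) is trivial.

Assume (b). Adding a multiple of $N$ to both sides, we may assume that $\Xi'$ is effective. Let $\rho:\wt D\to D$ be the \'etale cover of degree $N$ induced by $\rho$. For large $e$ there is a rational section $r$ of $\O(e)|_D$ such that $\Pi:=\dv(r)-\Xi''$ is effective and $\rho^*\Pi$ is very ample.

The pairs of distinct points in a fiber of $\rho$ form a curve, and each pair imposes two conditions on $|\rho^*\Pi|$. So a general member of this linear system contains no such pair. Each of its closed points then has the same residue field as its image in $D$, and so that image is good.

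Choose a general $\phi\in H^0(\wt D,\O(\rho^*\Pi))$ close to $1$. Its norm ${\rm Nm}(\phi)$ is close to $1$, so $\partial_v{\rm Nm}(\phi)=0$. The section $s:=r^Nh\,{\rm Nm}(\phi)$ satisfies $\partial_vs=0$ and
\[ \dv(s)=\Xi+\Xi'+\rho_*\big(\rho^*\Pi+\dv(\phi)\big). \]
This proves (c).
\end{proof}

\subsection{Two continuity statements}

\begin{lem}\label{open}
An effective zero-cycle on $U'_v$ which is close to one supported on good points is itself supported on good points.
\end{lem}

\begin{proof}
Otherwise there is a sequence of cycles converging to the given one, each containing a point which is not good. After passing to a subsequence, these points have the same residue field $K$ and converge in $U'(K)$. The limit lies over a good point, so it is good. This contradicts the local constancy of goodness on $U(K)$.
\end{proof}

\begin{lem}\label{cont}
Consider tuples $(s_1,\dots,s_{m+1})$ of sections on $H_v$ of fixed degrees, such that $s_1,\dots,s_m$ cut out a smooth curve $D\subset U'_v$, and $s_{m+1}$ has degree divisible by $N$ and vanishes on no component of $D$. Then $\partial_v(s_{m+1}|_D)$ is a locally constant function of the tuple.
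\end{lem}

\begin{proof}
We may assume that $v\notin S$. Let $\varpi$ be a prime element at $v$, let $\cH_v$ be the model over the integer ring of $k_v$, and let $\cH_0$ be its closed fiber. After multiplying by a power of $\varpi^N$, we may assume that the sections are integral.

Let $\Xi$ be the finite scheme of common zeros of the $s_i$ on $H_v$. The intersection product of the divisors of the $s_i$ on $\cH_v$ is the sum of the closure of $\Xi$ and a class $\xi\in\CH_1(\cH_0)$. The product of the first $m$ divisors is the sum of the closure of $D$ and a class in $\CH_2(\cH_0)$. The intersection of this last class with $\dv(s_{m+1})$ is divisible by $N$. Hence the image of $\xi$ in $\Theta$ is $\partial_v(s_{m+1}|_D)$. We show that $\xi$ is locally constant.

Let $\cH^\circ\subset\cH_v$ be the complement of the closure of $\Xi$, and let $\cH^\circ_0$ be its closed fiber. Only finitely many points of $\cH_0$ have been removed, so $\CH_1(\cH^\circ_0)=\CH_1(\cH_0)$. On $\cH^\circ$, the class $\xi$ is the localized top Chern class of the section $s=(s_i)$ of a sum of line bundles. It is obtained by intersecting the zero section with the normal cone of the zero scheme of $s$ (\cite{Fu}, \S14.1).

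On $\cH^\circ$ the ideal of this zero scheme contains some power $\varpi^c$. Suppose that $s'\equiv s\pmod{\varpi^{c+1}}$. Then locally on $\cH^\circ$ we have $s'=(1+\varpi M)s$ for a matrix $M$. So near $\cH^\circ_0$ the two sections have the same zero scheme, and the two embeddings of its normal cone into the vector bundle agree modulo $\varpi$. The cycle of the cone lies over the closed fiber, so it has the same image under both embeddings. Hence $s$ and $s'$ give the same $\xi$.
\end{proof}

\subsection{Proof of Key Lemma \ref{key}}
We first work at a finite place $v\in S_1$. Write $E_v=E'\times E''$ as in the definition of a balanced point, and let $\sum n_p\,p$ be the cycle of $\zeta_v|_{E''}$. All $n_p$ are divisible by $N$. Choose a generator $(\theta',\theta'')$ of the $k_v$-algebra $E_v$ with $\theta'$ invertible. For small $\epsilon\in k_v^\times$, the point
\[ \big(\zeta_v,(\theta',\epsilon\theta'')\big)\in U'(E_v) \]
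is a closed immersion. Let $\Xi_\epsilon$ be its image.

Let $\tau$ be the coordinate on the new factor $\P^1$. The part of $\Xi_\epsilon$ coming from $E''$ and lying over $p$ is defined in $p\times\P^1$ by the characteristic polynomial of $\epsilon\theta''$ over $k_v(p)$. Hence, as $\epsilon\to0$, the subscheme $\Xi_\epsilon$ converges in the Hilbert scheme to
\[ \Xi_0=\Spec(E')\ \sqcup\ \coprod_p\Spec\big(k_v(p)[\tau]/(\tau^{n_p})\big). \]
The tangent spaces of $\Xi_0$ have dimension at most one, and $H\setminus U'$ is a curve. So by Bertini's theorem there are sections $s_1^0,\dots,s_m^0$ vanishing on $\Xi_0$ which cut out a smooth curve $D_0\subset U'_v$. We take them of one large degree $e_0\ge\nu$, the same for all finite $v\in S_1$. A curve obtained in this way is a linear section of an irreducible projective variety, so it is geometrically connected.

The divisor $\Xi_0$ on $D_0$ satisfies condition (b) of Lemma \ref{merge} with $h=1$. So there is a good section for $(D_0,\Xi_0)$ whose degree is at least $\nu$ and is so large that it extends to a section $s^0_{m+1}$ on $H_v$.

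Let $\Xi$ be a subscheme of length $\nu$ close to $\Xi_0$. Every subscheme of length $\nu$ imposes independent conditions on the sections of degree at least $\nu$. So the sections of a given such degree vanishing on $\Xi$ form a vector bundle over the Hilbert scheme. In particular there are sections $s_i$ close to $s_i^0$ $(1\le i\le m+1)$ which vanish on $\Xi$. For any such choice, $s_1,\dots,s_m$ cut out a smooth curve $D\subset U'_v$. The effective cycle $\dv(s_{m+1}|_D)-\Xi$ is close to $\dv(s^0_{m+1}|_{D_0})-\Xi_0$. By Lemmas \ref{open} and \ref{cont}, the section $s_{m+1}$ is good for $(D,\Xi)$.

\smallskip
We now return to $k$. For each finite $v\in S_1$ fix a small $\epsilon$. By weak approximation, choose $\theta_j\in E_j$ converging to $(\theta',\epsilon\theta'')$ at each such $v$. For large $j$, the point $(\zeta_j,\theta_j)$ embeds $\Spec(E_j)$ as a subscheme $\Xi\subset U'$ which is close to $\Xi_0$ at each of these places. Fix such a $j$.

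Apply weak approximation to the $k$-vector space of sections of degree $e_0$ vanishing on $\Xi$. We obtain a smooth geometrically connected curve $D\subset U'$ containing $\Xi$, such that $(D_v,\Xi)$ has a good section for every finite $v\in S_1$. For $v\notin S_1$ the divisor $\Xi$ is supported on good points, so condition (b) of Lemma \ref{merge} holds with $\Xi'=-\Xi$.

Choose a finite set $S_2\supset S_1$ outside of which the closure of $D$ is smooth and contained in $\cU\times\P^1$. For $v\notin S_2$, every closed point of $D_v$ is good and $\partial_v=0$. By Lemma \ref{merge} there is an $e$ such that $\O(Ne)|_D(-\Xi)$ is very ample and $(D_v,\Xi)$ has a good section $s_v$ of degree $Ne$ for every finite $v\in S_2$.

The universal divisor of this very ample linear system is a projective bundle over $D$, so it is geometrically integral. We apply Hilbert's irreducibility theorem with weak approximation \cite{Ek}. It gives a section $s$ of $\O(Ne)|_D$ over $k$, close to $s_v$ for every finite $v\in S_2$, such that
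\[ \dv(s)=\Xi+p, \]
where $p$ is a closed point whose residue field $L$ is linearly disjoint from $\Omega$.

Let $y\in U(L)$ be the image of $p$. It is good at the places above $S_2$ by Lemma \ref{open}, and at the other places by the choice of $S_2$. Taking degrees gives $[L:k]\equiv-\nu\pmod N$. Finally $\partial_vs=0$ for every $v$, so $\zeta_j+y=0$ in $\Theta$ by \eqref{vert}. This finishes the proof of Key Lemma \ref{key}, and with it the proofs of Theorems \ref{main2} and \ref{main1}. \qed

\end{document}
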